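\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\B{\mathbb{B}}
\newcommand\T{\mathbb{T}}
\newcommand\cP{\mathcal{P}}
\newcommand\cK{\mathcal{K}}
\newcommand\cG{\mathcal{G}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}
\newcommand\mm{\mathsf{m}}
\newcommand\bA{\mathbf{A}}
\newcommand{\jp}[1]{\langle{#1}\rangle}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Profile decomposition for convex polynomial symbols]{Linear profile decompositions for dispersive equations with convex polynomial symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

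\begin{abstract}
We prove an $L^2$ linear profile decomposition for $iu_t+\phi(D)u=0$, in every dimension, where $\phi$ is any convex polynomial whose Hessian determinant is not identically zero. The error is small in all non-endpoint Strichartz norms with the optimal weight, and the symbol may vary along the sequence. On the way we prove the endpoint Stein--Tomas inequality with affine surface measure for the graphs of these polynomials, with a constant depending only on the dimension and the degree. As an application, we obtain a dichotomy for the existence of extremizers.
\end{abstract}
\maketitle

\section{Introduction}

Fix $d\geq1$ and $m\geq2$. We study the equations
\begin{equation}\label{E:eq}
\begin{cases}
iu_t+\phi(D)u=0,\qquad D=-i\nabla,\\
u(0)=u_0\in L^2_x(\R^d),
\end{cases}
\end{equation}
where $\phi$ belongs to the class $\cP$ of real convex polynomials of degree at most $m$ for which $J_\phi=\det\nabla^2\phi\not\equiv0$. Examples are the fourth order Schr\"odinger symbols $|\xi|^4+\mu|\xi|^2$, $\mu\geq0$, and the anisotropic symbols $\xi_1^4+|\xi|^2-\xi_1^2$ of nonlinear optics \cite{FIS}.

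Our main result, Theorem~\ref{T:lpd}, is a linear profile decomposition for the whole class. Given symbols $\phi_n\in\cP$ and an $L^2_x$-bounded sequence of data, it writes a subsequence as a sum of asymptotically orthogonal profiles and an error. Each profile lives on ellipsoids adapted to $\phi_n$, and after rescaling it evolves according to a limiting symbol in $\cP$. The error is small in the norm on the left side of
\begin{equation}\label{E:ST}
\|J_\phi^{\frac1{dq}}(D)e^{it\phi(D)}f\|_{L^q_tL^r_x}\leq C_{d,m,q}\|f\|_{L^2_x},\qquad \tfrac2q+\tfrac dr=\tfrac d2,\quad 2<q,r<\infty.
\end{equation}
We also prove this inequality (Theorem~\ref{T:ST}). By the Knapp example, its weight is optimal up to a constant factor.

Jiang, Shao and Stovall \cite{JSS} obtained the decomposition for $\phi=|\xi|^4+\mu|\xi|^2$, with $\mu$ fixed and $q=r$, following the one dimensional work of Jiang, Pausader and Shao \cite{JPS}. Di and Yan \cite{DY} and Di, Liu and Yan \cite{DLY} then treated $|\xi|^\alpha$ for real $\alpha\geq2$. For the Schr\"odinger equation, see \cite{MV,CK,BV}. In these works the curvature vanishes at no more than one point. In higher dimensions the proofs split frequency space into annuli on which the surface is elliptic, and apply Tao's bilinear theorem \cite{Tao} there. For $\phi\in\cP$ the curvature may vanish on unbounded sets, and the natural caps may change in both eccentricity and orientation, so this reduction is not available.

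When $q=r$, \eqref{E:ST} is the endpoint $L^2$ restriction estimate with affine surface measure. Such estimates are known for curves \cite{KPV}, for homogeneous and mixed homogeneous surfaces in $\R^3$ \cite{CKZ,Palle}, and for certain polynomial surfaces of revolution \cite{Stovall}. The closest result is that of Lee and Oh \cite{LO}, who prove the endpoint estimate for compact pieces of convex analytic hypersurfaces of finite type when $d=2,3$, and come arbitrarily close to the endpoint when $d=4$. They use the decay of oscillatory integrals damped by $J_\phi^{1/2}$, which can fail for $d\geq5$ \cite{CDMM}. We treat only polynomials, but our bound is global, uniform in the coefficients, and valid in all dimensions. To our knowledge it is new in this generality.

We now describe the proofs. In Section~\ref{S:ST} we prove \eqref{E:ST}. On time intervals of a given length, we replace the weight by a larger one that is smooth on the caps of Bruna, Nagel and Wainger \cite{BNW}. This gives a local estimate just below the critical exponent. Where $J_\phi$ is much smaller than its majorant there is a power gain, which lets us pass the critical exponent. We can then sum over time scales in the manner of Keel and Tao \cite{KT}.

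Section~\ref{S:inverse} contains the main step, an inverse theorem for \eqref{E:ST}. No bilinear estimate for the graph of $\phi$ is used. A rigidity lemma shows that a convex polynomial is a bounded perturbation of a quadratic form on the set where its unit caps are not small. By compactness, the known decomposition for the Schr\"odinger equation then controls any bounded range of scales. The remaining scales are handled by a counting argument, modelled on Bourgain's bush argument \cite{Bourgain} and Wolff's two-ends condition \cite{Wolff}, which is insensitive to the shapes of the caps.

In Section~\ref{S:lpd} we deduce the profile decomposition by the usual induction (cf.\ \cite{BG,JSS}). In Section~\ref{S:extreme} we apply it to extremizers.

\section{The Strichartz inequality}\label{S:ST}

We call the pairs $(q,r)$ in \eqref{E:ST} admissible. For such a pair, put $\theta=\frac12-\frac1r=\frac2{dq}$ and
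$$
S_\phi(t)=e^{it\phi(D)},\qquad E_\phi f(t)=J_\phi^{\theta/2}(D)S_\phi(t)f .
$$
We often drop the subscript $\phi$. The Fourier transform is unitary, and $\B$ is the closed unit ball. Implicit constants may depend on $d$, $m$ and the exponents, but not on $\phi$.

\begin{theorem}[Strichartz inequality]\label{T:ST}
If $\phi\in\cP$ and $(q,r)$ is admissible, then $\|E_\phi f\|_{L^q_tL^r_x}\lesssim\|f\|_{L^2_x}$.
\end{theorem}

We first need some geometry. Let $\phi_\xi(v)=\phi(\xi+v)-\phi(\xi)-\nabla\phi(\xi)\cdot v$. The polynomial $\phi_\xi(sv)=\sum_{k\geq2}a_ks^k$ is nonnegative and monotone on each half line. By equivalence of norms on polynomials, it is comparable to $\sum|a_k||s|^k$. Hence
\begin{equation}\label{E:growth}
K^2\phi_\xi(v)\lesssim\phi_\xi(\pm Kv)\lesssim K^m\phi_\xi(v),\qquad K\geq1.
\end{equation}
Moreover $\phi_\xi(v)>0$ for $v\neq0$. Otherwise $\phi_\xi$ would vanish on a line, so by convexity it would be constant on all parallel lines, and $J_\phi\equiv0$. Thus $\nabla\phi$ is a bijection of $\R^d$, and the \emph{caps}
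$$
\kappa(\xi,h)=\kappa_\phi(\xi,h)=\{v:\phi_\xi(v)\leq h\},\qquad h>0,
$$
are convex bodies with $-\kappa\subset C\kappa$. By John's theorem, for a fixed large $C_0=C_0(d,m)$ there are matrices $A=A(\xi,h)$ with
\begin{equation}\label{E:John}
A\B\subset\kappa(\xi,h)\subset C_0A\B .
\end{equation}

\begin{definition}
A \emph{frame} for $\phi$ is a tuple $\gamma=(h,\xi,A,x,t)$ with $(x,t)\in\R^{d+1}$ and $(h,\xi,A)$ satisfying \eqref{E:John}. Its \emph{normalized symbol} is $\Phi(\eta)=h^{-1}\phi_\xi(A\eta)$. With $V=|\det A|$, we define a unitary operator $g_\gamma$ by
$$
\widehat{g_\gamma\psi}(\zeta)=V^{-1/2}e^{-i(x\cdot\zeta+t\phi(\zeta))}\widehat\psi(A^{-1}(\zeta-\xi)).
$$
\end{definition}

Normalized symbols lie in the compact set $\cK$ of convex polynomials $\Phi$ of degree at most $m$ with $\Phi(0)=0$, $\nabla\Phi(0)=0$, $\Phi\leq1$ on $\B$, and $\Phi(\eta)\geq1$ for $|\eta|\geq C_0$. By \eqref{E:growth}, each $\Phi\in\cK$ satisfies $\Phi(\eta)\gtrsim|\eta|^2$ for $|\eta|\geq1$. So $\nabla\Phi$ is onto, and $\cK\subset\cP$ by Sard's theorem. Since $J_\Phi(\eta)=h^{-d}V^2J_\phi(\xi+A\eta)$,
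\begin{equation}\label{E:rescale}
|E_\phi g_\gamma\psi(s,y)|=h^{\frac1q}V^{\frac1r}\bigl|E_\Phi\psi\bigl(h(s-t),A^T(y-x+(s-t)\nabla\phi(\xi))\bigr)\bigr|.
\end{equation}
This identity does not use \eqref{E:John}. It shows that \eqref{E:ST} is unchanged if we multiply $\phi$ by a positive number, add an affine function, or make an affine change of variables. We call symbols related in this way \emph{equivalent}.

Write $|v|_{\xi,h}=|A(\xi,h)^{-1}v|$ and $V(\xi,h)=|\det A(\xi,h)|$.

\begin{lemma}\label{L:caps}
Let $K\geq1$.

\textup{(a)} $K^{-1/2}|v|_{\xi,h}\lesssim|v|_{\xi,Kh}\lesssim K^{-1/m}|v|_{\xi,h}$.

\textup{(b)} If $|\xi'-\xi|_{\xi,h}\leq K$, then $K^{-C}|v|_{\xi,h}\lesssim|v|_{\xi',h}\lesssim K^C|v|_{\xi,h}$.

\textup{(c)} $\jp{|\xi'-\xi|_{\xi,h}}\lesssim\jp{h^{-1}A(\xi,h)^T(\nabla\phi(\xi')-\nabla\phi(\xi))}\lesssim\jp{|\xi'-\xi|_{\xi,h}}^{m-1}$.
\end{lemma}

\begin{proof}
Part (a) is \eqref{E:growth}. By compactness, $\Phi_\eta(v)\sim1$ for $\Phi\in\cK$, $|\eta|\leq1$ and $|v|=1$. This gives (b) for $K=1$. In general, apply that case at height $CK^mh$ and use (a). Part (c) holds because $|\eta|\lesssim\Phi(\eta)/|\eta|\leq|\nabla\Phi(\eta)|\lesssim|\eta|^{m-1}$ for $|\eta|\geq1$.
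\end{proof}

A \emph{net at height $h$} is a maximal family of pairwise disjoint ellipsoids $\xi_j+cA_j\B$, where $A_j=A(\xi_j,h)$ and $c$ is a fixed small constant. Let $V_j=|\det A_j|$. By (b), the sets $\xi_j+A_j\B$ cover $\R^d$. By (b) and a comparison of volumes, $\#\{j:|\xi-\xi_j|_{\xi_j,h}\leq K\}\lesssim K^C$ for every $\xi$. As $\nabla\phi$ is onto, (c) gives
\begin{equation}\label{E:sum}
\sup_{v\in\R^d}\sum_j\jp{h^{-1}A_j^T(v+\nabla\phi(\xi_j))}^{-N}\lesssim1
\end{equation}
for a large integer $N=N(d,m)$, which we now fix. Choose $\chi_j\geq0$ supported in $\xi_j+2A_j\B$, with $\sum\chi_j^2=1$ and with $\chi_j(\xi_j+A_j\,\cdot)$ uniformly bounded in each $C^k$. Put
$$
W_h=h^{1/q}\Bigl(\sum_jV_j^{-2\theta}\chi_j^2\Bigr)^{1/2}\sim h^{1/q}V(\cdot,h)^{-\theta}.
$$
Since $J_\Phi(0)\lesssim1$ on $\cK$, and by (a), we have $J^{\theta/2}\lesssim W_h\lesssim W_{Kh}$ uniformly in $K\geq1$.

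\begin{lemma}\label{L:disp}
Let $b_j$ be supported in $\xi_j+2A_j\B$, with $\|b_j(\xi_j+A_j\,\cdot)\|_{C^N}\leq1$. If $K^{-1}\leq h|t|\leq K$, then
$$
\Bigl\|\sum_jV_j^{-2\theta}b_j(D)S(t)\Bigr\|_{L^{r'}\to L^r}\lesssim K^C.
$$
\end{lemma}

\begin{proof}
Replace $V_j^{-2\theta}$ by $V_j^{-z}$. For $\operatorname{Re}z=0$, the operator is bounded on $L^2$. After rescaling and integrating by parts, the kernel of $b_j(D)S(t)$ is $O(K^CV_j\jp{A_j^T(x+t\nabla\phi(\xi_j))}^{-N})$. So for $\operatorname{Re}z=1$, \eqref{E:sum} bounds the $L^1\to L^\infty$ norm by $CK^C$. Now apply Stein's interpolation theorem.
\end{proof}

\begin{lemma}\label{L:local}
If $2\leq s<q$ and $I$ is an interval of length $1/h$, then
$$
\|W_h(D)S(t)f\|_{L^s_tL^r_x(I\times\R^d)}\lesssim|I|^{\frac1s-\frac1q}\|f\|_{L^2_x}.
$$
\end{lemma}

\begin{proof}
Fix $\beta_0\in C_c^\infty(2\B)$ equal to 1 on $\B$, and let $\beta(\xi)=\beta_0(A(0,H)^{-1}\xi)$. For $h\leq H$, let $M(h)$ be the best constant in the inequality with $\beta W_h$ in place of $W_h$. Bernstein's inequality gives $M(H)\lesssim1$.

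Let $Kh\leq H$, where $K$ is a large integer. Split $I$ into $K$ equal intervals, split $F$ into the corresponding pieces $F_a$, and expand
$$
\Bigl\|\sum_a\int(\beta W_h)(D)S(-t)F_a(t)\,dt\Bigr\|_2^2 .
$$
By Lemma~\ref{L:caps}(a),(b), Lemma~\ref{L:disp} applies to a constant multiple of $b_j=\beta^2\chi_j^2$. Thus the pairs of non-adjacent intervals contribute
$$
O(K^Ch^{2/q}\|F\|_{L^1_tL^{r'}_x}^2)=O(K^C|I|^{\frac2s-\frac2q}\|F\|^2_{L^{s'}_tL^{r'}_x}).
$$
For equal or adjacent intervals, use Cauchy--Schwarz, $W_h\lesssim W_{Kh}$, and $\sum_a\|F_a\|_{L^{s'}_tL^{r'}_x}^2\leq\|F\|_{L^{s'}_tL^{r'}_x}^2$. We obtain
$$
M(h)^2\leq CK^C+CK^{-2(\frac1s-\frac1q)}M(Kh)^2 .
$$
Fix $K$ so that the last coefficient is at most $\frac12$. Then $M(h)\lesssim1$ when $H=K^nh$, and we let $n\to\infty$.
\end{proof}

Theorem~\ref{T:ST} follows by duality from the next proposition, with $\varrho=2$.

\begin{proposition}\label{P:time}
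There exists $a\in(1,q')$ such that, with $\alpha_I=|I|^{\frac1{q'}-\frac1a}\|F\|_{L^a_tL^{r'}_x(I\times\R^d)}$,
$$
\|E_\phi^*F\|_2^2\lesssim\sum_I\alpha_I^2,\qquad\Bigl(\sum_I\alpha_I^\varrho\Bigr)^{1/\varrho}\lesssim\|F\|_{L^{q'}_tL^{r'}_x}\quad(\varrho>q').
$$
The sums run over all dyadic intervals.
\end{proposition}

\begin{proof}
The second bound holds for any $a<q'$ (cf.\ \cite{BV}). Let $H(t)=\|F(t)\|_{r'}$, with $\|H\|_{q'}=1$, and split $H$ on $I$ at height $|I|^{-1/q'}$. For the large parts, the sum of the $a$-th powers is
$$
\int H^a\sum_{2^l>H^{-q'}}2^{l(a/q'-1)}\,dt\lesssim1.
$$
For the small parts, H\"older's inequality bounds the sum of the $\varrho$-th powers by
$$
\int H^\varrho\sum_{2^l\leq H^{-q'}}2^{l(\varrho/q'-1)}\,dt\lesssim1.
$$

For the first bound, we may assume by density that $F$ is a Schwartz function with compact spatial frequency support. Decompose $\{t\neq t'\}$ into Whitney squares $I\times I'$, where $|I|=|I'|=1/h\sim\operatorname{dist}(I,I')$. It suffices to show that
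$$
\mathcal B(F,F')=\int_I\int_{I'}\langle J^\theta(D)S(t'-t)F(t),F'(t')\rangle\,dt'\,dt
$$
satisfies, for some $s\in(q,\infty)$,
\begin{equation}\label{E:Whitney}
|\mathcal B(F,F')|\lesssim|I|^{\frac2s-\frac2q}\|F\|_{L^{s'}_tL^{r'}_x}\|F'\|_{L^{s'}_tL^{r'}_x};
\end{equation}
we then take $a=s'$.

Take a net at height $h$ and put $J_j=h^{-d}V_j^2J$. On the support of $\chi_j$, this is the Hessian determinant of a normalized symbol, so $0\leq J_j\lesssim1$. On this range write $u^\theta=\sum_{n\geq0}\zeta_n(u)$, with $\zeta_n$ smooth and supported where $u\sim2^{-n}$. Then
$$
J^\theta=\sum_{n\geq0}h^{2/q}\sum_jV_j^{-2\theta}\chi_j^2\zeta_n(J_j),
$$
and correspondingly $\mathcal B=\sum\mathcal B_n$. The $n$-th multiplier is $O(2^{-n\theta}W_h^2)$. By Cauchy--Schwarz and Lemma~\ref{L:local}, $\mathcal B_n$ satisfies \eqref{E:Whitney} with any exponent $s_0\in[2,q)$ and an extra factor $2^{-n\theta}$. By Lemma~\ref{L:disp}, it satisfies \eqref{E:Whitney} with exponent $\infty$ and an extra factor $2^{nN}$.

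Choose $\tau>0$ with $N\tau<(1-\tau)\theta$, and then choose $s_0>(1-\tau)q$. Interpolation gives \eqref{E:Whitney} for $\mathcal B_n$ with $s=s_0/(1-\tau)>q$ and an extra factor $2^{-cn}$. We sum in $n$.
\end{proof}

\section{The inverse Strichartz inequality}\label{S:inverse}

\begin{proposition}[Inverse Strichartz]\label{P:inverse}
Let $(q,r)$ be admissible. There are a compact set $\mathcal C\subset L^2_x$ and numbers $c(\eps)>0$ with the following property. If $\phi\in\cP$, $\|f\|_2\leq1$ and $\|E_\phi f\|_{L^q_tL^r_x}\geq\eps$, then $|\langle f,g_\gamma\psi\rangle|\geq c(\eps)$ for some frame $\gamma$ and some $\psi\in\mathcal C$.
\end{proposition}

We will reduce this to a statement about wave packets at unit scale. Fix a net at height 1, and let $\Phi_j$ be the normalized symbol at $\xi_j$. Let $\T$ be the set of pairs $T=(j,k)$ with $1\leq V_j<2$ and $k\in\Z^d$. Define
$$
\widehat{\psi_T}(\xi)=(2\pi)^{-d/2}V_j^{-1/2}\chi_j(\xi)e^{-ik\cdot A_j^{-1}\xi}.
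$$
By Fourier series, $\sum_k\langle f,\psi_{j,k}\rangle\psi_{j,k}=\chi_j^2(D)f$. In particular, $\sum_T|\langle f,\psi_T\rangle|^2\leq\|f\|_2^2$.

We call a function $F$ on $[0,1]\times\R^d$ \emph{normalized} if $\|F(t)\|_1\leq1$ and $\|F(t)\|_2\leq1$ for all $t$. We write
$$
c_T(F)=\int_0^1\langle F(t),S(t)\psi_T\rangle\,dt .
$$

\begin{proposition}\label{P:tight}
For each $\eps>0$ there is a number $n_0=n_0(\eps,d,m)$ such that, for every normalized $F$, some set $\T_0\subset\T$ with at most $n_0$ elements satisfies $\sum_{T\notin\T_0}|c_T(F)|^2\leq\eps$.
\end{proposition}

We postpone its proof and derive the inverse inequality first.

\begin{proof}[Proof of Proposition~\ref{P:inverse}]
Let $u=E_\phi f$, and let $F$ be the unit vector of $L^{q'}_tL^{r'}_x$ dual to $u$. Then $\|F(t)\|_{r'}\sim_\eps\|u(t)\|_r^{q-1}$ and $\|E_\phi^*F\|_2\geq\eps$. Proposition~\ref{P:time}, with $q'<\varrho<2$, gives an interval $I$ with $\alpha_I\gtrsim_\eps1$. Translating time and multiplying $\phi$ by a constant, we may assume $I=[0,1]$. All time norms are now taken over this interval. As $(q-1)a<q$, H\"older's inequality and Theorem~\ref{T:ST} give $\|u\|_{L^s_tL^r_x}\gtrsim_\eps1$ for each $s\in[2,q]$.

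Next we fix the volume of the caps. Let $f_l=\sum_{2^l\leq V_j<2^{l+1}}\chi_j^2(D)f$ and $u_l=E_\phi f_l$. Let $1/r_\pm=1/r\mp\delta$, with $\delta$ so small that there are admissible pairs $(q_\pm,r_\pm)$, and fix $2<s<\min(r,q_+,q_-)$. On the support of $\widehat{f_l}$ we have $J^{\theta/2}\lesssim2^{-l\theta}$. Lemma~\ref{L:local}, applied to $(q_\pm,r_\pm)$, therefore gives
\begin{equation}\label{E:pm}
\|u_l\|_{L^s_tL^{r_\pm}_x}\lesssim2^{\pm\delta l}\|f_l\|_2 .
\end{equation}
We have $(L^{r_-},L^{r_+})_{1/2,s}=L^{r,s}\subset L^r$. Applying the $J$-method \cite[Chapters 3 and 5]{BL} at each time, and then integrating, we get
$$
\Bigl\|\sum_{l\in Z}u_l\Bigr\|_{L^s_tL^r_x}^s\lesssim\sum_{l\in Z}\|f_l\|_2^s,\qquad Z\subset\Z .
$$
Since $\sum\|f_l\|_2^2\leq1$ and $s>2$, all but $O_\eps(1)$ values of $l$ may be discarded. Thus $\|u_l\|_{L^s_tL^r_x}\gtrsim_\eps1$ for some $l$, and hence also $\|u_l\|_{L^2_tL^r_x}\gtrsim_\eps1$. After dilating $\xi$, and the net with it, we may assume $l=0$.

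Put $v=u_0$, so that
$$
v(t)=\sum_{T\in\T}\langle f,J^{\theta/2}(D)\psi_T\rangle S(t)\psi_T.
$$
The coefficients are bounded in $\ell^2$, and $\|v(t)\|_2\lesssim1$. Let $G=v1_{\{|v|\geq1/L\}}$. Then $\|v(t)-G(t)\|_r\lesssim L^{2/r-1}$, so $\|G\|_{L^2_tL^r_x}\gtrsim_\eps1$ for a suitable $L=L(\eps)$. By \eqref{E:pm} and H\"older's inequality,
$$
1\lesssim_\eps\iint|G|^2=\iint v\overline G=\sum_T\langle f,J^{\theta/2}(D)\psi_T\rangle\overline{c_T(G)} .
$$
Since $G/(CL)$ is normalized, Proposition~\ref{P:tight} shows that $|\langle f,J^{\theta/2}(D)\psi_T\rangle|\gtrsim_\eps1$ for some $T$.

Finally, $J^{\theta/2}(D)\psi_T=g_\gamma\psi$, where $\widehat\psi=J_{\Phi_j}^{\theta/2}\chi$ and $\chi$ is supported in $2\B$ with bounded $C^1$ norm. By Arzel\`a--Ascoli, all such $\psi$ lie in one compact set. Undoing the rescalings takes frames to frames.
\end{proof}

The proof of Proposition~\ref{P:tight} uses the geometry of lines. Every line in spacetime transverse to $\{t=0\}$ has the form $\ell(t)=x-t\nabla\phi(\xi)$ for a unique $(x,\xi)$. For $\lambda\geq1$ put
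$$
\|y\|_{\ell,\lambda}=\lambda^{-1}\sup_{v\in\kappa(\xi,\lambda)}|y\cdot v|\sim\lambda^{-1}|A(\xi,\lambda)^Ty| .
$$
This is continuous in $\lambda$. It is nonincreasing in $\lambda$ by convexity, and by Lemma~\ref{L:caps}(a),
\begin{equation}\label{E:dualnorm}
K^{-1}\|y\|_{\ell,\lambda}\leq\|y\|_{\ell,K\lambda}\lesssim K^{-1/2}\|y\|_{\ell,\lambda},\qquad K\geq1.
\end{equation}
Define the tube $\ell^\lambda=\{(t,y):0\leq t\leq1,\ \|y-\ell(t)\|_{\ell,\lambda}\leq1\}$. Let $\rho(\ell,\tilde\ell)$ be the least $\lambda\geq1$ such that $(t,\tilde\ell(t))\in\ell^\lambda$ for all $t\in[0,1]$. If $\rho(\ell,\tilde\ell)\leq\lambda$, then $\|\cdot\|_{\ell,\lambda}\sim\|\cdot\|_{\tilde\ell,\lambda}$ by Lemma~\ref{L:caps}(c),(b). Together with \eqref{E:dualnorm}, this gives the following facts.

\begin{itemize}
\item[(L1)] Up to constant factors, $\rho$ is symmetric and obeys the triangle inequality. If $\rho(\ell,\tilde\ell)\leq\lambda$, then $\tilde\ell^\lambda\subset\ell^{C\lambda}$.
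\item[(L2)] If $z,z'\in\ell^\lambda$ have times at least $\sigma$ apart, then the line $\ell(z,z')$ through them satisfies $\rho(\ell,\ell(z,z'))\lesssim_\sigma\lambda$.
\item[(L3)] If $\lambda=\rho(\ell,\tilde\ell)>R\geq1$, then the times at which $\ell^R$ meets $\tilde\ell^R$ lie in an interval of length $O((R/\lambda)^{1/2})$. Indeed, $\|\ell(t)-\tilde\ell(t)\|_{\ell,\lambda}$ is $O((R/\lambda)^{1/2})$ at those times, while its maximum on $[0,1]$ is 1.
\item[(L4)] Take a net $(\xi_i,A_i)$ at height $\lambda$. For $B=(i,k)$, $k\in\Z^d$, let $\ell_B(t)=\lambda A_i^{-T}k-t\nabla\phi(\xi_i)$. Every line is within $\rho$-distance $C\lambda$ of some $\ell_B$, and within distance $K\lambda$ of $O_K(1)$ of them.
\end{itemize}

In the setting of (L4), define
$$
\varpi_B(t,y)=\jp{\lambda^{-1}A_i^T(y-\ell_B(t))}^{-N},\qquad\mm_B=\iint\varpi_B|F| .
$$
When $\lambda=1$ we use the net fixed above. This defines $\ell_T$, $\varpi_T$ and $\mm_T$, and integration by parts gives $|S(t)\psi_T|\lesssim\varpi_T^3$ for $0\leq t\leq1$.

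In the lemmas below, $F$ and $F'$ are normalized and vanish outside time intervals $I,I'\subset[0,1]$ at distance at least $\sigma$. We put
$$
a_T=|c_T(F)|,\qquad d\mu=|F|\,dt\,dy,\qquad\mu_t(Y)=\int1_Y(t,y)|F(t,y)|\,dy,
$$
and primes denote the same quantities for $F'$. Summing first in $k$ and then using \eqref{E:sum}, we find that $\sum_B\varpi_B(z)\varpi_B(z')\lesssim_\sigma1$ when the times of $z,z'$ are $\sigma$-separated. Hence, at every height,
\begin{equation}\label{E:twopoint}
\sum_B\mm_B\mm_B'\lesssim_\sigma1.
\end{equation}

\begin{lemma}\label{L:bush}
Given $\sigma$, $R$ and $K$, there are $\Lambda\geq1$ and $c>0$ such that the following holds. Suppose that $\mathbb S\subset\T$ and $\sum_{T\in\mathbb S}a_Ta_T'\geq1/R$. Suppose that for each $T\in\mathbb S$ there is a set $Y_T\subset\ell_T^R\cap(I\times\R^d)$ with
\begin{equation}\label{E:twoends}
\mu(Y_T)\geq a_T/R,\qquad\sup_t\mu_t(Y_T)\leq Ra_T,
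\end{equation}
and that $\mu(\ell_T^\Lambda)\leq Ka_T$. Suppose the same for the primed quantities. Then $a_T\geq c$ for some $T\in\mathbb S$.
\end{lemma}

By Lemma~\ref{L:caps}(b), there is $c_0=c_0(d,m)>0$ such that $|\kappa_{\Phi_{j_0}}(\eta,1)|\geq2c_0$ whenever $V_j,V_{j_0}\in[1,2)$ and $\xi_{j_0}+A_{j_0}\eta$ lies in the support of $\chi_j$. Let $\cK_M$ be the set of $\Phi\in\cK$ for which there is a quadratic form $Q$ with $M^{-1}|\eta|^2\leq Q(\eta)\leq M|\eta|^2$ and
$$
|\partial^\alpha(\Phi-Q)(\eta)|\leq M\quad\text{for all $\alpha$, whenever }|\kappa_\Phi(\eta,1)|\geq c_0 .
$$

\begin{lemma}[Rigidity]\label{L:rigid}
$\cK=\bigcup_{M\geq1}\cK_M$.
\end{lemma}

\begin{lemma}\label{L:base}
Given $M$, $\sigma$ and $\eps$, there is a number $K$ such that, for every $\Lambda\geq1$, some open set $\cU\subset\cK$ containing $\cK_M$ has the following property, for all $\phi$, $F$ and $F'$. Use \textup{(L4)} at height $\Lambda$ to assign to each $T$ an index $B(T)$ with $\rho(\ell_{B(T)},\ell_T)\leq C\Lambda$. Then the sum of $a_Ta_T'$ over those $T=(j,k)$ for which
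$$
\Phi_j\in\cU\quad\text{and}\quad\bigl(a_T\leq\mm_{B(T)}/K\ \text{ or }\ a_T'\leq\mm_{B(T)}'/K\bigr)
$$
is at most $\eps$.
\end{lemma}

It is essential that $K$ does not depend on $\Lambda$. We prove the three lemmas at the end of the section.

\begin{proof}[Proof of Proposition~\ref{P:tight}]
We claim that for all $\sigma,\delta>0$ there is $\eta>0$ such that
\begin{equation}\label{E:claim}
\sum_{T:\,a_T\leq\eta}a_Ta_T'\leq\delta
\end{equation}
for all $\phi$ and all pairs $F,F'$ as above.

Granting this, split a normalized $F$ into pieces $F_1,\dots,F_n$ on time intervals of length $\sigma=1/n$. Then $\|c(F_i)\|_{\ell^2}\leq1/n$. The set $\T_0=\{T:\max_i|c_T(F_i)|>\eta\}$ has at most $\eta^{-2}$ elements. Expanding the square, we get $\sum_{T\notin\T_0}|c_T(F)|^2\leq3/n+n^2\delta$, which proves the proposition.

Suppose that \eqref{E:claim} fails for fixed $\sigma,\delta$, along a sequence $(\phi_n,F_n,F_n')$ with $\eta_n\to0$. We mostly suppress $n$. Let $\nu_n$ be the measure on $\cK$ that places mass $a_Ta_T'$ at $\Phi_j$ for each $T=(j,k)$ with $a_T\leq\eta_n$. Its total mass lies in $[\delta,1]$, so a subsequence converges weakly to a measure $\nu$ of mass at least $\delta$. By Lemma~\ref{L:rigid}, we can fix $M$ so that $\cK_M$ has outer $\nu$-measure greater than $\delta/2$.

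We first arrange \eqref{E:twoends}. Let $c_T(t)=\langle F(t),S(t)\psi_T\rangle$ and $b_T=\|c_T(\cdot)\|_{L^2_t}$. Then $a_T\lesssim\min(\mm_T,b_T)$ and $\sum b_T^2\leq1$. By \eqref{E:twopoint}, for a small $\eps_0=\eps_0(\sigma,\delta)$, the indices with
$$
a_Ta_T'\leq\eps_0(\mm_T\mm_T'+b_Tb_T')
$$
contribute at most $\delta/8$ to $\sum a_Ta_T'$. We discard them. The others satisfy $\mm_T+b_T\lesssim_{\sigma,\delta}a_T$, and likewise with primes.

For such a $T$, Cauchy--Schwarz shows that $|c_T(t)|\geq a_T/2$ on a set of times of measure at least $(a_T/2b_T)^2\gtrsim_{\sigma,\delta}1$. By Markov's inequality, on a subset $I_T\subset I$ of at least half this measure we also have
$$
\int\varpi_T|F(t)|\,dy\lesssim_{\sigma,\delta}a_T.
$$
By \eqref{E:dualnorm}, $\varpi_T\lesssim R_0^{-1/2}$ off $\ell_T^{R_0}$ and $\varpi_T\gtrsim R_0^{-N}$ on it. If $R_0=R_0(\sigma,\delta)$ is large and $t\in I_T$, the region outside $\ell_T^{R_0}$ therefore contributes at most $a_T/4$ to $c_T(t)$, and so $\mu_t(\ell_T^{R_0})\sim_{\sigma,\delta}a_T$. Thus $Y_T=\ell_T^{R_0}\cap(I_T\times\R^d)$ satisfies \eqref{E:twoends} with some $R=R(\sigma,\delta)\geq\max(R_0,4/\delta)$. We construct $Y_T'$ in the same way.

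Now take $K$ from Lemma~\ref{L:base}, with $\eps=\delta/8$. By (L1), $\mu(\ell_T^\Lambda)\leq C_1\mm_{B(T)}$, with $C_1$ independent of $\Lambda$. Take $\Lambda$ and $c$ from Lemma~\ref{L:bush}, with parameters $\sigma,R,C_1K$. Then take $\cU$ from Lemma~\ref{L:base}. Since $\cU$ is open, $\nu_n(\cU)>\delta/2$ for large $n$.

Among the $T$ with $a_T\leq\eta_n$ and $\Phi_j\in\cU$, remove those discarded above and those described in Lemma~\ref{L:base}. The remaining set $\mathbb S$ satisfies $\sum_{\mathbb S}a_Ta_T'\geq\delta/4$ and all the other hypotheses of Lemma~\ref{L:bush}. Hence $\eta_n\geq c$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:bush}]
Implicit constants may depend on $\sigma$ and $R$. We may assume that $a_Ta_T'>0$ on $\mathbb S$. By (L2) and (L4), the sets $Y_T\times Y_T'$ have bounded overlap. Let $\cG$ be their union. Let $\pi$ be the measure on triples $(T,z,z')$ that equals $\mu\times\mu'$ on each $\{T\}\times Y_T\times Y_T'$. Its total mass is at least $R^{-3}$, and is $O(1)$. For such a triple, put
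\begin{align*}
G(\lambda)&=\mu\{y:(y,z')\in\cG,\ \rho(\ell_T,\ell(y,z'))\leq\lambda\},\\
G'(\lambda)&=\mu'\{y:(z,y)\in\cG,\ \rho(\ell_T,\ell(z,y))\leq\lambda\}.
\end{align*}
We claim that, for a suitable constant $C_2$ and each large $\lambda$, the inequalities
\begin{gather}
G'(2\lambda)-G'(\lambda)\leq\lambda^{-5/12}\mu(\ell_T^{C_2\lambda})\mu'(\ell_T^{C_2\lambda})/a_T,\label{E:incr}\\
\mu'(\ell_T^{C_2\lambda})\leq\lambda^{1/12}G'(\lambda)\label{E:dens}
\end{gather}
hold outside a set of $\pi$-measure $O(\lambda^{-1/12})$. By symmetry, the same is then true with primed and unprimed quantities exchanged.

For \eqref{E:incr}, fix $T$. If $(z,y)\in Y_{T_*}\times Y_{T_*}'$ and $\lambda<\rho(\ell_T,\ell(z,y))\leq2\lambda$, then $\rho(\ell_T,\ell_{T_*})\sim\lambda$ by (L1) and (L2). For such $T_*$, both $Y_{T_*}$ and $Y_{T_*}'$ lie in $\ell_T^{C_2\lambda}$. By (L3) and \eqref{E:twoends}, $\mu(Y_T\cap Y_{T_*})\lesssim\lambda^{-1/2}\mu(Y_{T_*})$. Summing over these $T_*$ and using bounded overlap, we get
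\begin{align*}
\int_{Y_T}\bigl(G'(2\lambda)-G'(\lambda)\bigr)\,d\mu(z)
&\leq\sum_{T_*}\mu(Y_T\cap Y_{T_*})\mu'(Y_{T_*}')\\
&\lesssim\lambda^{-1/2}\mu(\ell_T^{C_2\lambda})\mu'(\ell_T^{C_2\lambda}).
\end{align*}
By Markov's inequality, \eqref{E:incr} fails on a subset of $Y_T$ of $\mu$-measure $O(\lambda^{-1/12}a_T)=O(\lambda^{-1/12}\mu(Y_T))$. Multiply by $\mu'(Y_T')$ and sum in $T$.

For \eqref{E:dens}, fix $z$. Use (L4) at height $c'\lambda$, with $c'$ small, to cover the space of lines by balls $\mathfrak B$ with centers $\ell_B$ and radius $Cc'\lambda$. Suppose that $\mathfrak B$ contains $\ell(z,z')$ for a triple $(T,z,z')$ violating \eqref{E:dens}. Then every line of $\mathfrak B$ is within distance $\lambda$ of $\ell_T$. Hence, using (L1) and (L2),
\begin{align*}
\mu'\{y:(z,y)\in\cG,\ \ell(z,y)\in\mathfrak B\}&\leq G'(\lambda)<\lambda^{-1/12}\mu'(\ell_T^{C_2\lambda})\\
&\leq\lambda^{-1/12}\mu'\{y:\rho(\ell_B,\ell(z,y))\leq C_3\lambda\}.
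\end{align*}
The last sets have bounded overlap, by (L4). So the exceptional $z'$ have $\mu'$-measure $O(\lambda^{-1/12})$. Integrating in $z$ proves the claim, since each pair $(z,z')$ belongs to $O(1)$ triples.

Also, the triples with $\mu\{y:(y,z')\in\cG\}\leq c_1$ have $\pi$-measure $O(c_1)$. Take $c_1$ small and $\Lambda$ large. Then there is a triple for which $\mu\{y:(y,z')\in\cG\}>c_1$ and all four inequalities hold for every $\lambda=2^n\Lambda$, $n\geq0$.

For this triple, put $X=G/a_T$ and $X'=G'/a_T'$. By hypothesis, $X(\Lambda),X'(\Lambda)\leq K$. The four inequalities give
$$
X(2\lambda)-X(\lambda),\ X'(2\lambda)-X'(\lambda)\ \leq\ \lambda^{-1/4}X(\lambda)X'(\lambda).
$$
We may assume that $4K\sum_{n\geq0}(2^n\Lambda)^{-1/4}\leq1$. By induction, $X,X'\leq2K$ for all $\lambda=2^n\Lambda$. Letting $n\to\infty$, we obtain $c_1\leq2Ka_T$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:rigid}]
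Let $\Phi\in\cK$. By convexity, $\cV_k=\{v:\Phi(sv)=O(|s|^k)\text{ as }|s|\to\infty\}$ is a linear subspace.

We first split off $\cV_2$. If $v\in\cV_2$, then $\Phi(\eta+sv)\leq\frac12\Phi(2\eta)+\frac12\Phi(2sv)$. Thus $\Phi(\eta+sv)$ is quadratic in $s$. Its leading coefficient is a convex function of $\eta$ that is bounded above, hence is constant. It follows that $\Phi+s\partial_v\Phi$ is convex for all real $s$, so $\partial_v\Phi$ is linear. The common kernel $\cV'$ of these linear forms is a complement of $\cV_2$, and
$$
\Phi(v+\eta)=\Phi(v)+\Psi(\eta),\qquad v\in\cV_2,\quad\eta\in\cV',\quad\Psi=\Phi|_{\cV'} .
$$
Here $\Phi|_{\cV_2}$ is a positive definite quadratic form, and $\Psi$ has degree at least 3 on each line through 0. In particular, $\Psi(\eta)\gtrsim_\Psi|\eta|^3$ for $|\eta|\geq1$.

It suffices to show that any sequence $\xi_n\in\cV'$ with $\inf_n|\kappa_\Psi(\xi_n,1)|>0$ is bounded. For then we may take $Q(v+\eta)=\Phi(v)+|\eta|^2$.

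We use the quasi-homogeneous principal part of $\Psi$ at infinity; Schulz \cite{Schulz} uses the analogous construction at a point. Choose a basis $(e_i)$ of $\cV'$ and integers $3\leq m_1\leq m_2\leq\cdots$ such that $\cV_k\cap\cV'$ is spanned by the $e_i$ with $m_i\leq k$. Give $\eta_i$ weight $1/m_i$, and let $\delta_R\eta=(R^{1/m_i}\eta_i)_i$. By convexity, $R^{-1}\Psi\circ\delta_R$ is locally bounded as $R\to\infty$. Hence every monomial of $\Psi$ has weight at most 1.

Let $P=\lim R^{-1}\Psi\circ\delta_R$ be the part of weight 1. It is convex and nonnegative. Its zero set is a subspace invariant under $\delta_R$, so it is spanned by vectors of pure weight. But if $v\neq0$ has pure weight $1/k$, then $P(v)=\lim s^{-k}\Psi(sv)\neq0$. Thus $P$ vanishes only at 0, and tends to infinity at infinity.

Let $A_n$ satisfy \eqref{E:John} for $\kappa_\Psi(\xi_n,1)$. After multiplying on the right by an orthogonal matrix, we may take $A_n$ upper triangular. Let $D_n$ be its block diagonal part, the blocks corresponding to equal weights. The normalized symbols $\Psi_{\xi_n}\circ A_n$ have bounded coefficients, and their parts of weight 1 are $P\circ D_n$. Therefore $D_n$ is bounded. As $|\det D_n|=|\det A_n|$ is bounded below, $D_n^{-1}$ is bounded too.

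Consequently, the maps $\tau_n(\eta)=\xi_n+A_nD_n^{-1}\eta$ belong to the group $\mathcal N$ of affine maps with unipotent upper triangular linear part, and $\Psi\circ\tau_n$ is bounded modulo affine functions. The group $\mathcal N$ acts unipotently on the polynomials of degree at most $m$ modulo affine functions. By the Chevalley--Rosenlicht theorem \cite[Theorem~3.1.4]{CG}, a connected Lie group acting unipotently on a finite dimensional real vector space has closed orbits. By Baire's theorem, a closed orbit is homeomorphic to the quotient by the stabilizer. So if the stabilizer of $\Psi$ is trivial, then $\tau_n$ is bounded, and so is $\xi_n=\tau_n(0)$.

Suppose then that $\tau\in\mathcal N$ and $\Psi\circ\tau=\Psi+L$, with $L$ affine. For fixed $\eta$, the iterate $\tau^n\eta$ is a polynomial in $n$, say of degree $e$. Hence
$$
|\tau^n\eta|^3\lesssim_\Psi1+\Psi(\tau^n\eta)=1+\Psi(\eta)+\sum_{0\leq i<n}L(\tau^i\eta)=O(n^{e+1}).
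$$
This forces $e=0$, so $\tau\eta=\eta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:base}]
No constant in this proof depends on $\Lambda$. Let $\cU$ consist of those $\Phi\in\cK$ for which there is $\Phi^0\in\cK_M$ such that, on the ball $|\eta|\leq C_4\Lambda$,
$$
|\partial^\alpha(\Phi-\Phi^0)|<1\ \text{ for all }\alpha,\qquad\bigl||\kappa_\Phi(\eta,1)|-|\kappa_{\Phi^0}(\eta,1)|\bigr|<c_0 .
$$
Here $C_4=C_4(d,m)$ is large. Cap volumes are continuous in $(\Phi,\eta)$, so $\cU$ is open.

Fix $r_1\in(2,2+\frac4d)$ and an index $B=(i,k')$. Let $\T_B$ be the set of $T=(j,k)$ with $B(T)=B$ and $\Phi_j\in\cU$. Consider
$$
v=\sum_{T\in\T_B}\gamma_TS(t)\psi_T,\qquad\|\gamma\|_{\ell^2}\leq1.
$$
All norms are taken on $[0,1]\times\R^d$. We claim that
\begin{equation}\label{E:omega}
\|v\|_{r_1}\leq\omega(\|\gamma\|_{\ell^\infty}),
\end{equation}
where $\omega$ is bounded and nondecreasing, depends only on $M,d,m$, and satisfies $\omega(0+)=0$.

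Pick $(j_0,k_0)\in\T_B$ and change variables by $\xi=\xi_{j_0}+A_{j_0}\eta$. This replaces $\phi$ by $\Phi_{j_0}$ and changes the norm by a bounded factor. By Lemma~\ref{L:caps}, the frequency supports of all the packets lie in $|\eta|\leq C_4\Lambda$. By the choice of $c_0$ and $\cU$, on these supports $\Phi_{j_0}=Q+e$, where $e$ and all its derivatives are bounded by $M+1$. The caps there thus contain balls of radius $\gtrsim_M1$. They have volume $\sim1$, so the matrices $A_{j_0}^{-1}A_j$ and their inverses are $O_M(1)$.

The packets are therefore translates and modulations of a bounded family of Schwartz functions, with centers $\gtrsim_M1$ apart in phase space. Put $f=v(0)$. For $\widehat g\in C_c^\infty$, integration by parts gives
\begin{equation}\label{E:null}
\sup_{y_0,\eta_0}|\langle e(D)^nf,e^{i\eta_0\cdot y}g(y-y_0)\rangle|\lesssim_{M,n,g}\|\gamma\|_{\ell^\infty}.
\end{equation}
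Also $\|e(D)^nf\|_2\leq(M+1)^n$. After a linear change of variables of bounded distortion, $Q=|\eta|^2$ and
$$
v=\sum_{n\geq0}\frac{(it)^n}{n!}e^{-it\Delta}e(D)^nf.
$$
The operator $e^{-it\Delta}$ is bounded from $L^2$ to $L^{r_1}([0,1]\times\R^d)$. By dominated convergence and \eqref{E:null}, \eqref{E:omega} reduces to the following assertion: if $f_n$ is bounded in $L^2$ and tends weakly to zero after arbitrary translations and modulations, then $\|e^{-it\Delta}f_n\|_{r_1}\to0$.

To see this, we use the Schr\"odinger profile decomposition \cite{MV,CK,BV}; see also \cite[Section~4]{KV}. Along a subsequence, it gives $f_n=\sum_{j\leq L}G_n^j\psi^j+w_n^L$, where $\psi^j$ is the weak limit of $(G_n^j)^{-1}f_n$, the errors are uniformly bounded in $L^2$, and
$$
\lim_L\limsup_n\|e^{-it\Delta}w_n^L\|_{2+4/d}=0.
$$
Each $G_n^j$ is an $L^2$-normalized dilation by some $\lambda_n$, followed by a modulation, a translation, and $e^{it_n\Delta}$. The error is negligible in $L^{r_1}$, by H\"older's inequality.

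We may assume that $\lambda_n$ and $t_n$ have limits, possibly infinite. If $\lambda_n$, $1/\lambda_n$ and $t_n$ are all bounded, then $\psi^j=0$ by hypothesis. Otherwise, approximate $\psi^j$ by a Schwartz function $\psi$. Then
$$
\|e^{-it\Delta}G_n^j\psi\|_{L^{r_1}_x}^{r_1}\lesssim_\psi(\lambda_n+|t-t_n|/\lambda_n)^{-b},\qquad b=d(\tfrac{r_1}2-1)<2 .
$$
The right side tends to zero in measure on $[0,1]$. It is uniformly integrable, being at most $|t-t_n|^{-b/2}$. This proves \eqref{E:omega}.

Next, $\|\varpi_B^{-2}v\|_2\lesssim1$. Indeed, $\varpi_B^{-2}$ is a polynomial in $y$, so multiplying by it preserves the almost disjoint frequency supports for different $j$. For fixed $j$, we use $\varpi_B^{-2}|S(t)\psi_T|\lesssim\varpi_T$, which follows from $\varpi_T\lesssim\varpi_B$. With $\frac1{r_2}=\frac12(\frac12+\frac1{r_1})$, H\"older's inequality now gives
$$
\|\varpi_B^{-1}v\|_{r_2}\lesssim\omega(\|\gamma\|_{\ell^\infty})^{1/2}.
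$$

Let $P_i$ be the multiplier $\beta_0(A_i^{-1}(\xi-\xi_i)/C)$, with $C$ so large that $P_iv=v$. Put
$$
b_B=\|\varpi_BP_iF\|_2,\qquad n_B=\mm_B^\tau b_B^{1-\tau},\qquad\tau=1-\tfrac2{r_2}.
$$
The supports of these multipliers have bounded overlap, so $\sum_Bb_B^2\lesssim1$. The decay of their kernels gives $\|\varpi_BP_iF\|_1\lesssim\mm_B$, whence $\|\varpi_BP_iF\|_{r_2'}\lesssim n_B$.

For a subset of $\T_B$, let $X$ be the $\ell^2$ norm of $c_T(F)$ over that subset. If $X>0$, take $\gamma_T=c_T(F)/X$ on the subset and $\gamma_T=0$ elsewhere. Then $X=\langle P_iF,v\rangle$, so
$$
X\lesssim b_B,\qquad X\lesssim\omega(\|\gamma\|_{\ell^\infty})^{1/2}n_B\lesssim_Mn_B .
$$
Now suppose that $a_T\leq\mm_B/K$ on the subset. Either $X\leq K^{-1/2}\mm_B$, or $\|\gamma\|_{\ell^\infty}\leq K^{-1/2}$. In both cases,
$$
X\lesssim\bigl(K^{-\tau/2}+\omega(K^{-1/2})^{1/2}\bigr)n_B .
$$
The same estimates hold for $F'$. By H\"older's inequality and \eqref{E:twopoint}, $\sum_Bn_Bn_B'\lesssim_\sigma1$. Applying Cauchy--Schwarz on each $\T_B$, we conclude that the sum in the lemma is $O_{M,\sigma}(K^{-\tau/2}+\omega(K^{-1/2})^{1/2})$. This is at most $\eps$ for large $K$.
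\end{proof}

\section{Linear profile decomposition}\label{S:lpd}

Let $p=\frac{2(d+2)}d$. In $L^p_{t,x}$ norms, $E_\phi$ is the operator associated with $q=r=p$.

\begin{theorem}[Linear profile decomposition]\label{T:lpd}
Let $\phi_n\in\cP$, and let $(u_n)$ be bounded in $L^2_x$. Along a subsequence, there exist $L_0\in\{0,1,\dots,\infty\}$ and, for each integer $1\leq j\leq L_0$, a nonzero $\psi^j\in L^2_x$ and frames $\gamma_n^j=(h_n^j,\xi_n^j,A_n^j,x_n^j,t_n^j)$ for $\phi_n$, with the following properties. The normalized symbols $\Phi_n^j$ converge to some $\Phi^j\in\cK$. With $g_n^j=g_{\gamma_n^j}$, define $w_n^L$ for finite $L\leq L_0$ by
$$
u_n=\sum_{j=1}^Lg_n^j\psi^j+w_n^L.
$$
Then, for every admissible pair $(q,r)$,
\begin{equation}\label{E:error}
\lim_{L\to L_0}\limsup_{n\to\infty}\|E_{\phi_n}w_n^L\|_{L^q_tL^r_x}=0.
\end{equation}
For $j\neq k$,
\begin{equation}\label{E:ortho}
\begin{aligned}
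&\frac{h_n^j}{h_n^k}+\frac{h_n^k}{h_n^j}+|(A_n^j)^{-1}(\xi_n^k-\xi_n^j)|+h_n^j|t_n^k-t_n^j|\\
&\qquad+\bigl|(A_n^j)^T\bigl(x_n^k-x_n^j+(t_n^k-t_n^j)\nabla\phi_n(\xi_n^j)\bigr)\bigr|\longrightarrow\infty .
\end{aligned}
\end{equation}
Finally, for each finite $L\leq L_0$,
\begin{equation}\label{E:L2}
\|u_n\|_2^2-\sum_{j=1}^L\|\psi^j\|_2^2-\|w_n^L\|_2^2\longrightarrow0.
\end{equation}
\end{theorem}

The profiles also decouple in the Stein--Tomas norm.

\begin{proposition}[Orthogonality of profiles]\label{P:ortho}
Along this subsequence,
$$
\|(E_{\phi_n}g_n^j\psi^j)(E_{\phi_n}g_n^k\psi^k)\|_{L^{p/2}_{t,x}}\to0\qquad(j\neq k),
$$
and
$$
\lim_{n\to\infty}\|E_{\phi_n}u_n\|_{L^p_{t,x}}^p=\sum_j\|E_{\Phi^j}\psi^j\|_{L^p_{t,x}}^p .
$$
\end{proposition}

For $\phi=|\xi|^4+\mu|\xi|^2$ we have $\phi_\xi(v)\sim|v|^4+(\mu+|\xi|^2)|v|^2$. The caps are then comparable to balls, and after modifying the profiles we may take each $A_n^j$ to be scalar. The quotient of $(\mu+|\xi|^2)^{1/q}$ by $J_\phi^{\theta/2}$ is a Mikhlin multiplier, uniformly in $\mu$. So the theorem contains the decomposition of \cite{JSS}, and extends it to mixed norms and to arbitrary sequences $\mu_n\geq0$.

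The proof of the theorem relies on the following lemma. Note that, by Lemma~\ref{L:caps}, boundedness of the expression in \eqref{E:ortho} is symmetric in $j$ and $k$.

\begin{lemma}\label{L:weak}
If \eqref{E:ortho} holds, then $(g_n^j)^{-1}g_n^k\to0$ in the weak operator topology. Otherwise, a subsequence converges in the strong operator topology.
\end{lemma}

\begin{proof}
Suppress $n$. Let $\tau=h^j(t^k-t^j)$, and let $y$ be the vector in the last term of \eqref{E:ortho}. Up to a unimodular constant, the Fourier transform of $(g^j)^{-1}g^k\psi$ is
$$
(V^j/V^k)^{1/2}e^{-i(y\cdot\eta+\tau\Phi^j_n(\eta))}\widehat\psi\bigl((A^k)^{-1}(\xi^j-\xi^k+A^j\eta)\bigr).
$$
If the expression in \eqref{E:ortho} is bounded along a subsequence, then so are $(A^k)^{-1}A^j$ and its inverse, by Lemma~\ref{L:caps}. All parameters then converge along a further subsequence, which gives strong convergence.

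Now assume \eqref{E:ortho}, and consider $\langle g^k\psi,g^j\tilde\psi\rangle$ for test functions with Fourier transforms in $C_c^\infty$. We may pass to subsequences, and may assume that the two frequency supports meet. If $h^j/h^k$ tends to 0 or $\infty$, then so does $V^j/V^k$, by Lemma~\ref{L:caps}(a),(b). The inner product is $O(\min(V^j/V^k,V^k/V^j)^{1/2})$, so it tends to zero.

Otherwise, the first three terms in \eqref{E:ortho} are bounded, and $|\tau|+|y|\to\infty$. The amplitudes converge in $C_c^\infty$, and the phase divided by $|\tau|+|y|$ converges to a nonconstant polynomial. Its critical set is null, so integration by parts away from that set shows that the inner product tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:lpd}]
Set $w_n^0=u_n$. Suppose that $L$ profiles have been found, satisfying \eqref{E:ortho} and \eqref{E:L2}, with $(g_n^j)^{-1}w_n^L\rightharpoonup0$ for $j\leq L$. Let $\eps_L$ be the supremum of the norms of all weak subsequential limits of $g_{\gamma_n}^{-1}w_n^L$, over all sequences of frames. If $\eps_L=0$, we stop and put $L_0=L$.

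Otherwise, pass to a subsequence and choose frames such that
$$
(g_n^{L+1})^{-1}w_n^L\rightharpoonup\psi^{L+1},\qquad\|\psi^{L+1}\|_2\geq\eps_L/2,
$$
and $\Phi_n^{L+1}$ converges. Put $w_n^{L+1}=w_n^L-g_n^{L+1}\psi^{L+1}$. Weak convergence gives \eqref{E:L2} for $L+1$.

If \eqref{E:ortho} failed for some $j\leq L$ and $k=L+1$, then Lemma~\ref{L:weak} would give, along a subsequence,
$$
\|\psi^{L+1}\|_2^2=\lim_n\langle(g_n^j)^{-1}w_n^L,(g_n^j)^{-1}g_n^{L+1}\psi^{L+1}\rangle=0,
$$
which is false. So \eqref{E:ortho} holds, and by the lemma $(g_n^j)^{-1}w_n^{L+1}\rightharpoonup0$ for all $j\leq L+1$.

If the process never stops, take a diagonal subsequence. By \eqref{E:L2}, $\sum\|\psi^j\|_2^2<\infty$, so $\eps_L\to0$. In either case, \eqref{E:error} follows from Proposition~\ref{P:inverse} and the compactness of $\mathcal C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:ortho}]
We first show that
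\begin{equation}\label{E:cont}
\Phi_n\to\Phi\text{ in }\cK\quad\Longrightarrow\quad E_{\Phi_n}\psi\to E_\Phi\psi\text{ in }L^p_{t,x}\text{ for all }\psi\in L^2_x.
\end{equation}
By Theorem~\ref{T:ST}, we may assume that $\widehat\psi\in C_c^\infty(\{J_\Phi>0\})$, since the zero set of $J_\Phi$ is null. The convergence is then pointwise. For large $n$, stationary phase gives the bound $C_\psi\jp{(t,x)}^{-d/2}$, which lies in $L^p$. This proves \eqref{E:cont}.

By \eqref{E:rescale} and \eqref{E:cont}, to prove the first assertion we may replace $E_{\Phi^j_n}\psi^j$ by a fixed bounded function supported in $Z=[-R,R]\times R\B$, and likewise for $k$. Let $Z_n^j$ be the preimage of $Z$ under the affine map in \eqref{E:rescale}. It suffices to prove that
$$
|Z_n^j\cap Z_n^k|=o\bigl(|Z_n^j|^{1/2}|Z_n^k|^{1/2}\bigr).
$$

Suppose that this fails along a subsequence, and use coordinates in which $Z_n^j=Z$. Then $Z_n^k$ is a convex set of bounded volume that meets $Z$ in a set of volume bounded below. It therefore contains a ball of fixed radius inside $Z$, and so it is uniformly bounded. The same holds with $j$ and $k$ exchanged, so $h_n^j\sim h_n^k$. The center of $Z_n^k$ is bounded, which bounds the last two terms of \eqref{E:ortho}. The slope of its axis,
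$$
(h_n^j)^{-1}(A_n^j)^T(\nabla\phi_n(\xi_n^j)-\nabla\phi_n(\xi_n^k)),
$$
is bounded as well. By Lemma~\ref{L:caps}(c), this bounds the third term, contradicting \eqref{E:ortho}.

The second assertion follows from the first, from \eqref{E:error} and \eqref{E:cont}, and from the inequality
$$
\Bigl|\bigl|\sum_{j\leq L}z_j\bigr|^p-\sum_{j\leq L}|z_j|^p\Bigr|\lesssim_L\sum_{j\neq k}|z_jz_k||z_k|^{p-2}.\qedhere
$$
\end{proof}

\section{Application: a dichotomy for extremizers}\label{S:extreme}

Let $\bA(\phi)$ be the norm of $E_\phi:L^2_x\to L^p_{t,x}$. An extremizer for $\phi$ is a nonzero function at which this norm is attained. Let $\mathcal O(\phi)\subset\cK$ be the closure of the set of normalized symbols of $\phi$.

\begin{theorem}\label{T:dichotomy}
Let $\phi\in\cP$. Then $\bA(\Phi)\leq\bA(\phi)$ for all $\Phi\in\mathcal O(\phi)$, and in particular $\bA(|\xi|^2)\leq\bA(\phi)$. Every $L^2_x$-normalized extremizing sequence has a subsequence with
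$$
\|u_n-g_{\gamma_n}\psi\|_2\to0,
$$
where the normalized symbols of $\gamma_n$ converge to some $\Phi$ with $\bA(\Phi)=\bA(\phi)$, and $\psi$ is an extremizer for $\Phi$. Consequently, either $\phi$ has an extremizer, or $\bA(\phi)=\bA(\Phi)$ for some $\Phi\in\mathcal O(\phi)$ that is not equivalent to $\phi$ and has an extremizer.
\end{theorem}

Because the symbol may vary in Theorem~\ref{T:lpd}, we can also maximize over symbols.

\begin{theorem}\label{T:best}
The supremum of $\bA$ over $\cP$ is attained, at a symbol that has an extremizer.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{T:dichotomy} and~\ref{T:best}]
Equivalent symbols have the same norm, and $\bA$ is lower semicontinuous on $\cK$ by \eqref{E:cont}. This gives $\bA(\Phi)\leq\bA(\phi)$. Letting $h\to0$ at a point where $J_\phi>0$ shows that $\mathcal O(\phi)$ contains a quadratic form.

For Theorem~\ref{T:dichotomy}, take $\phi_n=\phi$ and $\bA_*=\bA(\phi)$. For Theorem~\ref{T:best}, take $\bA_*=\sup_\cP\bA$, which is finite by Theorem~\ref{T:ST}, and let $(\phi_n)$ be a maximizing sequence. In either case, let $\|u_n\|_2=1$ and $\|E_{\phi_n}u_n\|_p\to\bA_*$. Apply Theorem~\ref{T:lpd}. Each $\bA(\Phi^j)$ is at most $\bA_*$, so Proposition~\ref{P:ortho} and \eqref{E:L2} give
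$$
\bA_*^p=\sum_j\|E_{\Phi^j}\psi^j\|_p^p\leq\bA_*^p\sum_j\|\psi^j\|_2^p,\qquad\sum_j\|\psi^j\|_2^2\leq1 .
$$
Since $p>2$, there is exactly one profile, and it has norm 1. Hence $w_n^1\to0$ in $L^2_x$, and $\|E_{\Phi^1}\psi^1\|_p=\bA_*=\bA(\Phi^1)$. If $\Phi^1$ is equivalent to $\phi$, then \eqref{E:rescale} turns $\psi^1$ into an extremizer for $\phi$.
\end{proof}

For example, let $\phi$ be $|\xi|^4$ or $\xi_1^4+\xi_2^2+\dots+\xi_d^2$. Normalizing with diagonal matrices shows that every element of $\mathcal O(\phi)$ is quadratic or equivalent to $\phi$. So extremizers exist unless $\bA(\phi)=\bA(|\xi|^2)$. For $|\xi|^4$ this is the criterion of \cite{JSS}, and Oliveira e Silva and Quilodr\'an \cite{OQ} proved that the inequality is strict when $d=2$. Our arguments do not decide whether it is strict when $d\geq3$.

\end{document}
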